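\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lema}{Lemma}[section]
\newtheorem{theo}[lema]{Theorem}
\newtheorem{prop}[lema]{Proposition}
\theoremstyle{remark}
\newtheorem*{rema}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fH}{\mathfrak{H}}

\title[The Khavinson--Shapiro problem]{On the Khavinson--Shapiro problem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Khavinson--Shapiro problem asks whether ellipsoids are the only bounded domains in $\R^n$ on which the Dirichlet problem with polynomial, or entire, data always has a solution of the same kind.

We solve this problem for entire functions of finite order, in every dimension $n\geq3$ and with no assumption on the boundary. As a consequence, the answer for polynomials is positive whenever the degree of the solution is at most a constant multiple of the degree of the data. The versions with no restriction on growth are not settled here.
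\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a problem of Khavinson and Shapiro~\cite{KS}. Let $\Omega\subset\R^n$ be a bounded domain, and consider
\begin{equation}\label{eq:dir}
\Delta u=0\ \text{ in }\Omega,\qquad u=F\ \text{ on }\partial\Omega .
\end{equation}
If $\Omega$ is an ellipsoid, then
\begin{equation}\tag{$A$}\label{A}
\text{\eqref{eq:dir} has a polynomial solution for every polynomial }F.
\end{equation}
They proved that on an ellipsoid entire data also have entire solutions, and conjectured that each of these properties characterizes ellipsoids. Armitage~\cite{Ar} later showed that on an ellipsoid the order of the solution does not exceed the order of the data.

In the plane, after partial results such as \cite{KSt,Lu,Ti}, Shao and Zhan~\cite{SZ} have recently proved that \eqref{A} characterizes ellipses. For $n\geq3$ much less is known. Render proved the conjecture for algebraic boundaries whose leading form is non-negative~\cite{R1}, and for certain boundaries made of several hypersurfaces~\cite{R2}. Lundberg and Render~\cite{LR} treated the case in which $\deg u-\deg F$ is bounded.

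We consider arbitrary bounded domains and two conditions on the growth of the solution. The first one is
\begin{equation}\tag{$B$}\label{B}
\text{\eqref{A} holds, and }\deg u\leq\kappa\deg F\text{ for some constant }\kappa .
\end{equation}
A planar condition of this kind was studied in \cite{KSt}. The second one is weaker (Proposition~\ref{prop:suff}):
\begin{equation}\tag{$C$}\label{C}
\begin{split}
&\text{for every entire }F\text{ of exponential type,}\\
&\text{\eqref{eq:dir} has an entire solution of finite order.}
\end{split}
\end{equation}
When $\deg u-\deg F$ is bounded, a comparison of dimensions shows that the boundary is a quadric. Under \eqref{B} no such comparison is enough. For instance, on the complex cubic $zw=1+z^3$ every polynomial agrees with a sum $f(z)+g(w)$ of at most twice its degree. What has to be proved is that few harmonic polynomials lose much of their degree on a real boundary.

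Our argument for this resembles the one used by \'Alvarez, Bravo and Christopher~\cite{ABC} for the trigonometric moment problem. They write a vanishing condition as a linear relation between the branches of an algebraic function, and move this relation by the monodromy group. If its orbit is large enough, only the evident solutions are left, and the remaining groups are examined separately. For us the branches are the points where a null line meets the complexified boundary. The vanishing of a harmonic function relates each line to its reflections at those points, and these reflections take the place of the monodromy. In the plane, chains of such reflections are the lightning bolts of \cite{HS,Lu}.

Section~\ref{sec:pre} shows that a curved boundary produces infinite orbits. In Section~\ref{sec:alg} we deduce from \eqref{C} that the boundary is algebraic. In Section~\ref{sec:main} we give a condition \eqref{C*} on its equation which then forces $\Omega$ to be an ellipsoid. Section~\ref{sec:inf} proves \eqref{C*} unless the asymptotic cone consists of mirrors of a finite reflection group, and Section~\ref{sec:exc} proves it for these exceptional cones. Together they give the following result.

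\begin{theo}\label{theo:main}
Let $\Omega\subset\R^n$, $n\geq3$, be a bounded domain. The following are equivalent:
\begin{enumerate}
\item $\Omega$ is an ellipsoid.
\item $\Omega$ satisfies \eqref{B}.
\item For every entire $F$ of finite order, \eqref{eq:dir} has an entire solution of finite order.
\item $\Omega$ satisfies \eqref{C}.
\end{enumerate}
\end{theo}

Thus the conjecture is true for entire functions of finite order, and Armitage's theorem has a converse. We do not prove the conjecture under \eqref{A} alone, nor for entire solutions of unrestricted growth.

\section{Preliminaries: Norms and orbits of null lines}\label{sec:pre}

Throughout, $n\geq3$, $x\cdot y=\sum x_iy_i$ on $\C^n$, and $S$ is the unit sphere of $\R^n$. Let $P=\C[x_1,\ldots,x_n]$, and let $H\subset P$ be the space of harmonic polynomials. We write $P_m,H_m$ for the homogeneous parts and $P_{\leq m},H_{\leq m}$ for the elements of degree at most $m$. Recall that $\dim H_m\sim 2m^{n-2}/(n-2)!$.

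We give $P_m$ the norm of $L^2(S)$, with $S$ of mass one, and we put $\|F\|^2=\sum\|F_m\|^2$ when $F=\sum F_m$ with $F_m\in P_m$. The letters $c,C$ denote positive constants which may vary.

We use the following standard estimates for $F\in P_m$. We have $|F(x)|\leq(C|x|)^m\|F\|$ on $\C^n$, and $\|F\|$ agrees with the sum of the moduli of the coefficients of $F$ up to a factor $C^m$. Also $\sup_S|F|\leq(m+2)^C\|F\|$, and a fixed differential operator with polynomial coefficients has norm at most $(m+2)^C$ on $P_m$. An entire function $F$ has finite order if and only if $\|F_m\|=O(m!^{-c})$ for some $c>0$.

\begin{lema}\label{lema:remez}
If $g\neq0$ is a homogeneous polynomial, then $\|gq\|\geq(m+2)^{-C}\|q\|$ for all $q\in P_m$.
\end{lema}

\begin{proof}
By Bernstein's inequality on great circles, $|q|\geq\frac12\sup_S|q|$ on a cap of radius $r=1/(2m+2)$. By rescaling and homogeneity, the integral of $|g|^2$ over any cap of radius $r$ is at least $cr^C$.
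\end{proof}

A {\em null line} is an affine line in $\C^n$ together with a direction vector $\xi\neq0$ such that $\xi\cdot\xi=0$. A {\em complex great circle} is a curve $x\cos t+\xi\sin t$, with $x\cdot x=\xi\cdot\xi=1$ and $x\cdot\xi=0$, up to translation of $t\in\C$. Since $n\geq3$, each of these families is an irreducible variety. The manifold $\Gamma$ of oriented great circles of $S$ is Zariski dense in the second one.

Let $g$ be a squarefree polynomial, homogeneous if we deal with circles. Suppose that a line or a circle passes with velocity $\xi$ through a zero $x$ of $g$ at which $\xi\cdot\nabla g\neq0$ and $\nabla g\cdot\nabla g\neq0$. Its {\em reflection} at $x$ is the line or circle through $x$ with velocity
\begin{equation}\label{eq:refl}
\xi-2\,\frac{\xi\cdot\nabla g}{\nabla g\cdot\nabla g}\,\nabla g .
\end{equation}
Its {\em orbit} consists of everything obtained from it by finitely many reflections. The next proof uses the familiar pair of involutions attached to a glancing ray (see \cite{Me}).

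\begin{lema}\label{lema:orbits}
Let $g$ be real and squarefree. Suppose that one of its irreducible factors is real, has a smooth real zero, and does not define a hyperplane or a sphere. Then, for every $k$, all null lines in some non-empty Zariski open set have orbits with more than $k$ elements. If $g$ is homogeneous, the same holds for complex great circles.
\end{lema}

\begin{proof}
Let $\Sigma$ be the set of pairs $(x,\xi)$, where $x$ is a smooth zero of $g$ and $\xi$ is the velocity of a line, or circle, through $x$. There is $p_0=(x_0,\xi_0)\in\Sigma$ with $x_0$ real such that
\[
\xi_0\cdot\nabla g(x_0)=0,\qquad \nabla^2g(x_0)(\xi_0,\xi_0)\neq0 .
\]
Indeed, in the case of lines, the second fundamental form of the real hypersurface would otherwise vanish on all null tangent vectors. The hypersurface would be totally umbilic, hence locally a hyperplane or a sphere. In the case of circles its trace on $S$ would be totally geodesic.

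Near $p_0$ there are two holomorphic involutions of $\Sigma$. The first one, $\sigma$, is given by \eqref{eq:refl}. The second one, $\sigma'$, moves $x$ along the line or circle to the other nearby zero of $g$. Both fix pointwise the smooth hypersurface $\xi\cdot\nabla g=0$. The $(-1)$-eigenvector of $d\sigma(p_0)$ does not move $x$, while that of $d\sigma'(p_0)$ does. So these differentials are distinct reflections with the same mirror, and their product is unipotent and not the identity. Hence $\sigma\sigma'$ has infinite order.

Given $J$, there is therefore a non-empty open set of points $p$, with $\xi\cdot\nabla g\neq0$, for which the points $(\sigma\sigma')^jp$, $0\leq j\leq J$, are distinct. At most $2\deg g$ of them belong to the same line or circle. Taking $J$ large, we obtain a non-empty open set of lines or circles whose orbits have more than $k$ elements. This property only involves chains of at most $k$ reflections, so it defines a constructible set. Being Zariski dense, that set contains a Zariski open one.
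\end{proof}

\section{Sufficiency and reduction to an algebraic boundary}\label{sec:alg}

After a translation and a dilation, we assume that $\Omega$ contains the closed unit ball. When \eqref{eq:dir} has an entire solution, it is unique and we denote it by $DF$. By the maximum principle and the orthogonality of spherical harmonics,
\begin{equation}\label{eq:max}
\|DF\|\leq\sup_{\partial\Omega}|F| .
\end{equation}
We first recall the easy implications, which are essentially known \cite{KS,Ar}.

\begin{prop}\label{prop:suff}
In Theorem~\ref{theo:main}, $(1)\Rightarrow(2)\Rightarrow(3)\Rightarrow(4)$.
\end{prop}

\begin{proof}
If $\psi=0$ is an ellipsoid, the map $q\mapsto\Delta(\psi q)$ of $P_{\leq N-2}$ to itself is injective by the maximum principle, hence onto. This gives \eqref{B} with $\kappa=1$. If \eqref{B} holds and $\|F_k\|=O(k!^{-c})$, then $u=\sum_kDF_k$ converges on $\C^n$ and solves \eqref{eq:dir}. By \eqref{eq:max}, $\|u_m\|\leq\sum_{k\geq m/\kappa}C^{k+1}k!^{-c}$, so $u$ has finite order. The last implication is trivial.
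\end{proof}

Now we make \eqref{C} quantitative.

\begin{prop}\label{prop:unif}
If \eqref{C} holds, there is an integer $\kappa\geq2$ such that
\begin{equation}\label{eq:unif}
\|(Df)_m\|\leq C\,m!^{-1/\kappa}\|f\|\qquad\text{for all }N,\ f\in P_{\leq N},\ m>\kappa N .
\end{equation}
\end{prop}

\begin{proof}
The entire functions with $\sup_m m!\|F_m\|<\infty$ form a Banach space of functions of exponential type. The sets
\[
\{F\colon \|(DF)_m\|\leq j\,m!^{-1/j}\text{ for all }m\},\qquad j=1,2,\ldots
\]
cover this space. They are convex and symmetric, and they are closed by \eqref{eq:max}. By Baire's theorem one of them is a neighbourhood of zero. Thus $\|(Df)_m\|\leq CN!\,m!^{-1/j}\|f\|$ on $P_{\leq N}$. Take $\kappa=2j$ and use $N!^\kappa\leq(\kappa N)!$.
\end{proof}

The first part of the next proof is a version of Sadullaev's criterion~\cite{Sa} for algebraicity.

\begin{prop}\label{prop:alg}
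Assume \eqref{C}, and let $\Omega'$ be the interior of $\overline\Omega$. There is a real squarefree polynomial $\psi$ such that:
\begin{enumerate}
\item $\psi=0$ on $\partial\Omega'$, and every irreducible factor of $\psi$ is real and has a smooth real zero.
\item $Df=f$ on the complex hypersurface $\psi=0$, for every $f\in P$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $X\subset\C^n$ be the common zero set of the entire functions vanishing on $\partial\Omega$. Then $Df=f$ on $X$ for all $f\in P$, and $\dim X\leq n-1$ because $D(x\cdot x)\neq x\cdot x$.

Let $f\in P_{\leq k}$, $k\geq1$, and $x\in X$. We apply \eqref{eq:max} and \eqref{eq:unif} to $f^N$, whose norm is at most $C_f^N$, and get
\[
|f(x)|^N\leq\bigl(C(1+|x|)\bigr)^{\kappa kN}\sup_{\partial\Omega}|f|^N
+C\,C_f^N\sum_{m>\kappa kN}(C|x|)^m\,m!^{-1/\kappa}.
\]
The $N$-th root of the last term tends to zero. Therefore
\begin{equation}\label{eq:BW}
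|f(x)|\leq\bigl(C(1+|x|)\bigr)^{\kappa k}\sup_{\partial\Omega}|f|,\qquad x\in X .
\end{equation}

By resolution of singularities~\cite{BM}, there is a proper holomorphic map $\pi$ from a complex manifold of dimension at most $n-1$ onto a neighbourhood of $\partial\Omega$ in $X$. Choose finitely many relatively compact coordinate polydiscs such that the concentric ones of half the radius cover $\pi^{-1}(\partial\Omega)$. If $f\circ\pi$ vanishes to order $l$ at all the centers, then the Schwarz lemma and \eqref{eq:BW} give
\[
\sup_{\partial\Omega}|f|\leq2^{-l}C^k\sup_{\partial\Omega}|f| .
\]
So $f=0$ on $\partial\Omega$ when $l$ is a large fixed multiple of $k$. We have imposed $O(k^{n-1})$ linear conditions, while $\dim P_{\leq k}\sim k^n/n!$. Hence some non-zero real polynomial $p$ vanishes on $\partial\Omega$.

Now $\overline\Omega$ is the closure of a union of components of $\{p\neq0\}$, so it is semialgebraic. The set $\partial\Omega'=\partial\overline\Omega\subset\partial\Omega$ separates every small ball centered on it, so it has pure dimension $n-1$. Let $\psi=0$ be its Zariski closure. Each irreducible component contains a real $(n-1)$-dimensional piece of $\partial\Omega'$, which proves (1). An entire function vanishing on such a piece vanishes on the whole component, which proves (2).
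\end{proof}

\section{Main results}\label{sec:main}

Let $\psi=\psi_d+\cdots+\psi_0$ be the polynomial of Proposition~\ref{prop:alg}, where $\psi_j\in P_j$ and $\psi_d\neq0$. For $L\geq1$ and large $M$, put
\[
H(M,L)=H_M\oplus H_{M-1}\oplus\cdots\oplus H_{M-L+1}.
\]
For $u\in H(M,L)$, let $|u|_\psi$ be the minimum, over $q\in P_{\leq M-d}$, of the norm of the part of degree greater than $M-L$ of $u-\psi q$. This is a Hilbert seminorm. It is small when $u$ almost loses $L$ degrees on the hypersurface $\psi=0$. Our condition on $\psi$ is:
\begin{equation}\tag{$C^*$}\label{C*}
\begin{split}
&\text{there is $k$ such that, for each $L$ and all large $M$, every subspace}\\
&\text{of $H(M,L)$ on which $|u|_\psi\leq e^{-M}\|u\|$ has dimension $\leq k\dim H_M$.}
\end{split}
\end{equation}
The point is that $k$ does not depend on $L$.

\begin{theo}\label{theo:method}
If $\Omega$ satisfies \eqref{C} and $\psi$ satisfies \eqref{C*}, then $\Omega$ is an ellipsoid.
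\end{theo}

\begin{proof}
Suppose first that $d\geq3$. After a rotation we may assume that $\psi$ is monic of degree $d$ in $x_1$. Let $Q$ be the space of polynomials of degree less than $d$ in $x_1$, and let $\rho\colon P\to Q$ be the remainder modulo $\psi$. It does not increase the total degree, and its norm on $P_{\leq m}$ is at most $C_0^m$, for some $C_0>1$.

Let $f\in Q_{\leq N}$ and $u=Df$. The entire function $\sum_m\rho(u_m)$ is a polynomial of degree less than $d$ in $x_1$, and it agrees with $f$ on $\psi=0$. Since $\psi$ is squarefree, it equals $f$. Fix $L$, and for large $N$ choose $M$ with $\kappa N\leq M<\kappa N+L$ and $L\mid M-N$. By \eqref{eq:unif},
\begin{equation}\label{eq:tail}
\Bigl\|f-\rho\Bigl(\sum_{m\leq M}u_m\Bigr)\Bigr\|\leq\delta_N\|f\|,\qquad \delta_N=e^{-cN\log N}.
\end{equation}

Let $V=\bigoplus_{N<m\leq M}H_m$, and for $v\in V$ let $Tv$ be the part of degree greater than $N$ of $\rho v$. Split $V$ into $(M-N)/L$ spaces $H(M_i,L)$, and split the target in the same way. Then $T$ is block triangular, and its diagonal blocks satisfy $\|T_iv\|\geq|v|_\psi$. By \eqref{C*} and the spectral theorem, $\|T_iv\|\geq e^{-M}\|v\|$ on a subspace $V_i\subset H(M_i,L)$ of codimension at most $k\dim H_M$.

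Restrict $T$ to $\bigoplus V_i$ and project orthogonally onto $\bigoplus T_iV_i$. We obtain a square block triangular matrix of size $s=O(N^{n-1})$. Its determinant has modulus at least $e^{-Ms}$, and its singular values are at most $C_0^M$. If $\nu$ of them are smaller than $\delta_N^{1/2}$, then $\delta_N^{\nu/2}C_0^{Ms}\geq e^{-Ms}$, so $\nu=O(N^{n-1}/\log N)$. Hence
\begin{equation}\label{eq:lower}
\|Tv\|\geq\delta_N^{1/2}\|v\|\qquad\text{for }v\in V',
\end{equation}
where $V'\subset V$ has codimension at most $CN^{n-1}/L+o(N^{n-1})$, with $C$ independent of $L$.

On the other hand,
\[
\dim Q_{\leq N}-\dim H_{\leq N}\sim(d-2)N^{n-1}/(n-1)! .
\]
So if $L$ is large, then for all large $N$ there is $f\neq0$ in $Q_{\leq N}$ such that $u_m=0$ for $m\leq N$ and $v=\sum_{m\leq M}u_m\in V'$. By \eqref{eq:tail}, $\|Tv\|\leq\delta_N\|f\|$, and then \eqref{eq:lower} gives $\|v\|\leq\delta_N^{1/2}\|f\|$. Using \eqref{eq:tail} again,
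\[
\|f\|\leq(C_0^M\delta_N^{1/2}+\delta_N)\|f\|,
\]
which is false for large $N$.

Therefore $d\leq2$. Changing the sign of $\psi$ if necessary, its maximum on $\overline{\Omega'}$ is positive, and is attained at some $x_0\in\Omega'$. Then $\psi=\psi(x_0)-q(x-x_0)$ for a non-negative quadratic form $q$. Every line through $x_0$ meets $\partial\Omega'$, so $q$ is definite, and $\Omega'$ is the ellipsoid $\psi>0$. Finally $D\psi$ vanishes on $\partial\Omega'$, so $D\psi=0$ and $\psi=0$ on $\partial\Omega$. Hence $\Omega=\Omega'$.
\end{proof}

Theorem~\ref{theo:main} is thus a consequence of the following result.

\begin{theo}\label{theo:star}
Every real squarefree $\psi$ satisfying part $(1)$ of Proposition~\ref{prop:alg} satisfies \eqref{C*}.
\end{theo}

We call a real homogeneous polynomial {\em exceptional} if it is a product of pairwise non-proportional real linear forms, and the reflections in their kernels generate a finite group. We prove Theorem~\ref{theo:star} in Section~\ref{sec:inf} when $\psi_d$ is not exceptional, and in Section~\ref{sec:exc} when it is.

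\section{Leading forms with infinite orbits}\label{sec:inf}

\subsection{Limit measures}
Let $E_M\subset H_M$ be non-zero subspaces, where $M$ runs over an infinite set. Let $\Pi_M$ be the orthogonal projection of $L^2(S)$ onto $E_M$, and put $h=1/M$. Along a subsequence there is a probability measure $\mu$ on the unit cotangent bundle of $S$, invariant under the geodesic flow, such that
\[
\frac{\operatorname{tr}(\Pi_MB\,\Pi_M)}{\dim E_M}\longrightarrow\int b\,d\mu
\]
for every semiclassical differential operator $B$ on $S$ with principal symbol $b$. See \cite[Chapter~5]{Zw}, where the proofs apply unchanged to averages over orthonormal bases. We call $\mu$ a {\em limit measure}, and we always pass to a subsequence which defines it. By invariance, we may also regard $\mu$ as a measure on $\Gamma$.

If $\gamma\in\Gamma$ has oriented orthonormal frame $e_1,e_2$, let $b_\gamma\in H_M$ be the function $(x\cdot(e_1+ie_2))^M$ divided by its norm. It is defined up to a phase. Let $d\gamma$ be the invariant probability measure on $\Gamma$.

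\begin{lema}\label{lema:mass}
Put $\beta(\gamma)=\limsup\|\Pi_Mb_\gamma\|^2$.
\begin{enumerate}
\item If $\dim E_M=1$, then $\mu(\{\gamma\})\geq\beta(\gamma)$.
\item If $\dim E_M\geq\delta\dim H_M$ with $\delta>0$, then $\mu\leq\delta^{-1}\beta\,d\gamma$.
\end{enumerate}
\end{lema}

\begin{proof}
The self-adjoint operators $J_{jk}=-ih(x_j\partial_k-x_k\partial_j)$ preserve $H_M$ and have norm at most one on it. Their symbols are the Pl\"ucker coordinates of $\Gamma$.

Take coordinates in which $\gamma$ lies in the plane of $x_1,x_2$, so that $J_{12}b_\gamma=b_\gamma$. For a unit vector $u\in H_M$ and every $l$,
\[
\bigl\langle\bigl(\tfrac12(1+J_{12})\bigr)^lu,u\bigr\rangle\geq|\langle u,b_\gamma\rangle|^2 .
\]
As $l\to\infty$ the symbol of this operator decreases to the indicator function of $\{\gamma\}$. This proves (1).

Since $\sum_{j<k}J_{jk}^2=h^2M(M+n-2)$ tends to one, $J_{jk}b_\gamma\to0$ for all the other pairs $j<k$. Hence $Bb_\gamma-b(\gamma)b_\gamma\to0$, uniformly in $\gamma$, if $B$ is a polynomial in the $J_{jk}$. By Schur's lemma,
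\[
\operatorname{tr}(\Pi_MB\,\Pi_M)=\dim H_M\int_\Gamma\langle\Pi_MBb_\gamma,b_\gamma\rangle\,d\gamma .
\]
The symbols of these operators are dense in $C(\Gamma)$. So $\mu$ is the weak limit of $(\dim H_M/\dim E_M)\|\Pi_Mb_\gamma\|^2d\gamma$, and (2) follows from Fatou's lemma.
\end{proof}

\subsection{Almost divisible subspaces}
Let $g$ be a real homogeneous polynomial of positive degree. We say that $(E_M)$ is {\em almost divisible} by $g$ if there is $c>0$ such that every $u\in E_M$ can be written as
\begin{equation}\label{eq:almost}
u=gq+r,\qquad r\in P_M,\quad\|r\|\leq e^{-cM}\|u\| .
\end{equation}

The next lemma is the linear relation which we shall move along orbits. It is the usual law of reflection for Dirichlet eigenfunctions (compare \cite{GL,TZ}). Let $\Sigma_\R$ be the set of pairs $(\gamma,x)$ such that $\gamma\in\Gamma$ crosses $g=0$ transversally at $x\in S$. Lift $\mu$ to a measure $\tilde\mu$ on $\Sigma_\R$ by counting the crossings of each circle.

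\begin{lema}\label{lema:reflect}
If $g$ is squarefree and $(E_M)$ is almost divisible by $g$, then $\tilde\mu$ is invariant under the reflection \eqref{eq:refl}.
\end{lema}

\begin{proof}
Near a smooth zero of $g$ on $S$ take Fermi coordinates $(t,x')$, where $t$ is the signed distance to $g=0$. Let $(\tau,\xi')$ be the dual coordinates, so that $\tau^2=1-|\xi'|^2$ on the unit cotangent bundle. Let $B$ be an operator which differentiates only in $x'$, with symbol $b=(1-|\xi'|^2)^2b_0$. Here $b_0$ is a polynomial in $\xi'$ with smooth coefficients supported in the chart.

For a unit vector $u\in E_M$ put $v=gq$, as in \eqref{eq:almost}. Both $v$ and $Bv$ vanish on $t=0$. Also $(\Delta_S+M(M+n-2))v$ and $u-v$ are exponentially small, together with their derivatives of any fixed order. By Green's formula,
\[
\int_{t>0}\bigl(h[\Delta_S,B]u\bigr)\,\overline u\longrightarrow0
\]
uniformly in $u$. The symbol of $h[\Delta_S,B]$ is a non-zero constant times $\dot b$, the derivative of $b$ along the geodesic flow. On $t=0$ we have $\dot b=0$ almost everywhere for $\mu$. Indeed, $\dot b$ vanishes where $\tau=0$, and $\{t=0,\ \tau\neq0\}$ is a null set by invariance. So the sharp cut-off passes to the limit, by the Cauchy--Schwarz inequality, and $\int_{t>0}\dot b\,d\mu=0$.

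Integrating along each circle, this becomes
\[
\int\operatorname{sign}(\tau)\,\tau^4\,b_0(0,x',\xi')\,d\tilde\mu=0 .
\]
Since $b_0$ is arbitrary, $\tilde\mu$ is invariant under $\tau\mapsto-\tau$.
\end{proof}

At a crossing which is not real, the relation has only one term.

\begin{lema}\label{lema:real}
Suppose that $(E_M)$ is almost divisible by $g$ and that $\beta(\gamma)>0$. Then the restriction of $g$ to the plane of $\gamma$ is zero or a product of real linear forms.
\end{lema}

\begin{proof}
Along a subsequence there are unit vectors $u_M\in E_M$ with $|\langle u_M,b_\gamma\rangle|\geq c$. Use coordinates $z=x_1+ix_2$, $w=x_1-ix_2$, $y=(x_3,\ldots,x_n)$ in which $b_\gamma=z^M/\|z^M\|$. Suppose that the conclusion fails. Since $g$ is real, $g(1,w,0)$ is a non-zero polynomial with a root $w_0$ in the open unit disc. Put
\[
U_M(w,Y)=\|z^M\|\;u_M(1,w,Y/\sqrt M),\qquad |w|<1,\quad Y\in\C^{n-2}.
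\]
The monomial $z^M$ is orthogonal to the other monomials of degree $M$, so $U_M(0,0)=\langle u_M,b_\gamma\rangle$.

We claim that the $U_M$ are locally uniformly bounded. Put $\lambda=(n-2)/2$, $a_j=\lambda(\lambda+1)\cdots(\lambda+j-1)/j!$ and $\alpha_\pm=|x|^2\pm\sqrt{|x|^4-|x\cdot x|^2}$. By the Gegenbauer formula for zonal harmonics \cite[Chapter~IV]{SW}, the evaluation at $x\in\C^n$, as a functional on $H_M$, has squared norm
\begin{equation}\label{eq:zonal}
\frac{M+\lambda}{\lambda}\sum_{j=0}^Ma_ja_{M-j}\,\alpha_+^{M-j}\alpha_-^j .
\end{equation}
At $(1,0,0)$ this equals $(M+\lambda)a_M/\lambda$, and it also equals $\|z^M\|^{-2}$. At $(1,w,Y/\sqrt M)$ we have $\alpha_+=1+O(1/M)$ and $\alpha_-=|w|^2+O(1/M)$, locally uniformly. As $a_ja_{M-j}\leq(j+2)^Ca_M$, the claim follows.

Let $U$ be the limit of a subsequence. Then $U(0,0)\neq0$. The equation $\Delta u_M=0$ and Euler's identity give
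\[
4(M-1-w\partial_w-Y\cdot\partial_Y)\partial_wU_M+M\Delta_YU_M=0,
\]
so $4\partial_wU+\Delta_YU=0$.

Expanding the remainder $r$ of \eqref{eq:almost} in spherical harmonics, and using \eqref{eq:zonal} and $|x\cdot x|\leq\alpha_+$, we get $|r(x)|\leq M^C\alpha_+^{M/2}\|r\|$. For fixed $Y$, the polynomial $g(1,w,Y/\sqrt M)$ has a root $w_M\to w_0$, and the bound on $r$ shows that $U_M(w_M,Y)\to0$. Hence $U(w_0,\cdot)=0$. By the equation for $U$, all its derivatives in $w$ vanish at $w=w_0$. So $U=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:density}
If $g$ is not exceptional and $(E_M)$ is almost divisible by $g$, then $\dim E_M=o(M^{n-2})$.
\end{prop}

\begin{proof}
If $g$ has a repeated factor, we follow Brelot and Choquet~\cite{BC}. Write \eqref{eq:almost} as $u=g_1^2q+r$, with $g_1$ real and not constant. Since $\deg q<M$, $u$ is orthogonal to $q$ in $L^2(S)$, so $\|g_1q\|^2\leq\|r\|\,\|q\|$. By Lemma~\ref{lema:remez}, $\|q\|\leq M^Ce^{-cM}\|u\|$. Thus $u=0$ for large $M$.

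Now let $g$ be squarefree, and suppose that $\dim E_M\geq\delta\dim H_M$ along a subsequence, with limit measure $\mu$. By Lemma~\ref{lema:mass}, $\mu$ is absolutely continuous and $\beta>0$ almost everywhere for $\mu$. Call $\gamma\in\Gamma$ {\em split} if the restriction of $g$ to its plane is a product of pairwise non-proportional real linear forms. All the complex crossings of a split circle are real and transversal. By Lemma~\ref{lema:real}, $\mu$-almost every circle is split. By Lemma~\ref{lema:reflect}, reflections preserve $\mu$-null sets. So for $\mu$-almost every $\gamma$, the whole orbit of $\gamma$ consists of split circles and $\beta(\gamma)>0$.

Take such a $\gamma$, and a subsequence along which $\|\Pi_Mb_\gamma\|^2\to\beta(\gamma)$. Let $\mu'$ be a limit measure of the lines $\C\,\Pi_Mb_\gamma$. By Lemma~\ref{lema:mass}, $\mu'$ has an atom at $\gamma$. By Lemma~\ref{lema:reflect}, it has an atom of the same mass at every circle of the orbit. So the orbit is finite.

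Hence the circles with finite orbit have positive measure for $d\gamma$. Since split circles exist, every irreducible factor of $g$ is real and has a smooth real zero. By Lemma~\ref{lema:orbits} all the factors are linear. The orbits are then those of the group generated by the corresponding reflections. This group is countable, and an orthogonal map other than $\pm1$ fixes only a null set of circles. So the group is finite and $g$ is exceptional.
\end{proof}

\subsection{Families of polynomials}
We now set up a language in which small errors can be ignored. Fix finite-dimensional Hilbert spaces $F_M$, for $M$ in an infinite set. A {\em family} is a sequence of linear maps
\[
F_M\longrightarrow\bigoplus_{|j|\leq J}P_{M+j}
\]
of norm $O(M^J)$, for some $J$. It is {\em negligible} if it is the sum of a sequence of rank $o(M^{n-2})$ and a sequence of norm $O(e^{-cM})$, for some $c>0$. Let $\fP$ be the space of families modulo negligible ones, and let $\fH\subset\fP$ consist of the classes of families with harmonic values. Both spaces are graded by $j$, and differential operators with polynomial coefficients act on $\fP$.

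\begin{lema}\label{lema:inj}
Let $T_M$ be linear maps from $H_M$ to Hilbert spaces. Suppose that, for every $c>0$, subspaces on which $\|T_Mu\|\leq e^{-cM}\|u\|$ have dimension $o(M^{n-2})$. If $(v_M)$ is a family with values in $H_{M+j}$ and $(T_{M+j}v_M)$ is negligible, then $(v_M)$ is negligible.
\end{lema}

\begin{proof}
On a subspace of codimension $o(M^{n-2})$, the map $T_{M+j}v_M$ has norm $O(e^{-cM})$. Require in addition that the value of $v_M$ be orthogonal to the singular vectors of $T_{M+j}$ with singular value at most $e^{-cM/2}$. These are $o(M^{n-2})$ further conditions, and on the remaining subspace $v_M$ has norm $O(e^{-cM/2})$.
\end{proof}

Applying this to the projection modulo the multiples of $g$, Proposition~\ref{prop:density} gives
\begin{equation}\label{eq:cap}
\fH\cap g\fP=0\qquad\text{if $g$ is not exceptional.}
\end{equation}

Now let $F_M\subset H(M,L)$ be subspaces on which $|u|_\psi\leq e^{-M}\|u\|$. Let $u_j\in\fH$ be the class of the projections $F_M\to H_{M-j}$. The polynomial $q\in\bigoplus_{0\leq j<L}P_{M-d-j}$ which realizes $|u|_\psi$ depends linearly on $u$. By Lemma~\ref{lema:remez}, applied $L$ times, its homogeneous components define classes $q_j\in\fP$. With a formal variable $\e$, put
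\[
\mathbf u=\sum_{j<L}\e^ju_j,\qquad\mathbf q=\sum_{j<L}\e^jq_j,\qquad
\psi^\e(x)=\e^d\psi(x/\e)=\psi_d+\e\psi_{d-1}+\cdots
\]
Then
\begin{equation}\label{eq:formal}
\mathbf u\equiv\psi^\e\,\mathbf q\pmod{\e^L}.
\end{equation}
To prove \eqref{C*} it is enough to find $k_0$, depending only on $\psi$, such that \eqref{eq:formal} implies
\begin{equation}\label{eq:goal}
\e^{k_0}\mathbf u\equiv0\pmod{\e^L}.
\end{equation}
Indeed, all but the last $k_0$ components are then negligible. So the projection onto those components is injective on a subspace of $F_M$ of codimension $o(M^{n-2})$. As the sequence $(F_M)$ is arbitrary, \eqref{C*} holds with $k=k_0+1$.

\begin{proof}[Proof of Theorem~\ref{theo:star} when $\psi_d$ is not exceptional]
By \eqref{eq:formal} we have $u_0=\psi_dq_0$. So $u_0=0$ by \eqref{eq:cap}, and $q_0=0$ by Lemma~\ref{lema:remez}. Then $u_1=\psi_dq_1$, and repeating the argument gives \eqref{eq:goal} with $k_0=0$.
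\end{proof}

\section{Leading forms with a finite reflection group}\label{sec:exc}

Assume now that $\psi_d$ is exceptional. Let $s_1,\ldots,s_d$ be its reflections and $W$ the finite group they generate. Here \eqref{eq:cap} fails, since every anti-invariant of $W$ is divisible by $\psi_d$. We shall deform each $s_j$ to an operator $S_j$ with $S_j\mathbf u\equiv-\mathbf u$, and show that the deformed group is infinite.

\subsection{Symmetries of the Laplacian}
Let $\cA$ be the algebra of differential operators with polynomial coefficients. The operators $\partial_i$ and $x_i\partial_j-x_j\partial_i$ generate a subalgebra $\cS_0$ which commutes with $\Delta$. The quotient $\cS=\cS_0/(\cS_0\cap\cA\Delta)$ acts on $H$ and on $\fH$.

The {\em order} of $A\in\cS$ is the least order of an operator congruent to $A$ modulo $\cA\Delta$. Its {\em symbol} is the principal symbol of such an operator, restricted to $\xi\cdot\xi=0$. Since $\xi\cdot\xi$ is irreducible, non-zero elements have non-zero symbols, and symbols multiply. So $\cS$ is a domain. It is Noetherian, being a quotient of the enveloping algebra of the Euclidean Lie algebra, and hence it has a skew field of fractions $\cK$ (see \cite[Chapters~1 and~2]{MR}). Orders and symbols extend multiplicatively to $\cK$.

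\begin{lema}\label{lema:torsion}
Every non-zero $A\in\cS$ is injective on $\fH$. Hence $\fH$ embeds in $\cK\otimes_\cS\fH$.
\end{lema}

\begin{proof}
Since $\cS$ and $\fH$ are graded, we may assume that $A$ is homogeneous. Let $l$ be its order and $a$ its symbol. On $H_M$, after restriction to $S$, the operator $h^lA$ is semiclassical, with symbol $a(x,x+i\eta)$ at the unit covector $(x,\eta)$. The pairs $(x,x+i\eta)$, multiplied by independent scalars, are Zariski dense in $\{\xi\cdot\xi=0\}$. So this real-analytic symbol vanishes only on a null set.

If $A$ is exponentially small on subspaces $E_M$, then $\int|a(x,x+i\eta)|^2d\mu=0$ for every limit measure $\mu$. Thus no limit measure is absolutely continuous, and $\dim E_M=o(M^{n-2})$ by Lemma~\ref{lema:mass}. Now apply Lemma~\ref{lema:inj}.
\end{proof}

The group $W$ acts compatibly on $\cK$ and on $\fH$. So the skew group ring $\cK\rtimes W$ acts on $\cK\otimes_\cS\fH$.

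\subsection{The deformed reflections}
Fix $s=s_j$, and take orthonormal coordinates $(t,x')$, $x'=(x_1,\ldots,x_{n-1})$, in which its mirror is $t=0$. Since $t$ is a simple factor of $\psi_d$, the equation $\psi^\e=0$ has a unique solution
\[
t=\varphi(x',\e)\in\e\,\C(x')[[\e]],
\]
which we call the $j$-th {\em branch}. For $i<n$ write
\[
\partial=\partial_t,\qquad R_i=x_i\partial-t\partial_i,\qquad
y_i=R_i\partial^{-1}=x_i-t\partial_i\partial^{-1},\qquad\varphi_i=\partial_i\varphi .
\]
We may invert $\partial$ in $\cA$ and in $\cS_0$, because $\operatorname{ad}\partial$ is locally nilpotent. The $y_i$ commute with each other and with $s$, and $[\partial_k,y_i]=\delta_{ik}$. The symbol of $y=(y_i)$ is the point where the null line $x+\C\xi$ meets $t=0$. In particular $p(y)$ has order zero for every non-zero $p\in\C(x')$. Define
\[
\Theta=\sum_{l\geq0}\frac{1}{l!}\,\varphi(y,\e)^l\,\partial^l\in1+\e\cK[[\e]],\qquad S_j=\Theta^{-1}s\,\Theta .
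\]

\begin{lema}\label{lema:odd}
If \eqref{eq:formal} holds, then $S_j\mathbf u\equiv-\mathbf u\pmod{\e^L}$.
\end{lema}

\begin{proof}
Let $r\colon P\to\C[x']\subset P$ be the restriction to $t=0$. It acts on $\fP$. Let $p\in\C[x']$, and let $m$ be so large that $A=\partial^{2m}p(y)$ lies in $\cS$. We claim that
\begin{equation}\label{eq:trace}
r(Av)=(-\Delta_{x'})^m(p\cdot rv),\qquad v\in H .
\end{equation}
Indeed, for large $m'$ the operator $p(y)\partial^{m'}$ lies in $\cS_0$ and is congruent to $p(x')\partial^{m'}$ modulo $t\cA$. Also $\partial^2=-\Delta_{x'}$ on $H$. This proves \eqref{eq:trace} for $v\in\partial^{m'}H$, and $\partial H=H$.

We work modulo $\e^L$. Choose $a\neq0$ in $\C[x']$ such that all the $a\varphi^l$ have polynomial coefficients. Substituting $t=\varphi$ in \eqref{eq:formal} gives, by Taylor's formula,
\[
\sum_l\frac1{l!}\,a\varphi^l\,r(\partial^l\mathbf u)=0 .
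\]
For large $m$, the element $\mathbf v=\partial^{2m}a(y)\Theta\mathbf u$ has coefficients in $\fH$, and $r\mathbf v=0$ by \eqref{eq:trace}. Then $\mathbf v+s\mathbf v=\mathbf v+s\mathbf v-2r\mathbf v$ has coefficients in $\fH\cap t^2\fP$; the quotient by $t^2$ is a family by Lemma~\ref{lema:remez}. By \eqref{eq:cap}, $\mathbf v+s\mathbf v=0$. Since $\partial^{2m}a(y)$ is invertible in $\cK$ and commutes with $s$, we obtain $(1+s)\Theta\mathbf u=0$.
\end{proof}

The monomials $y^\alpha\partial_{x'}^\beta\partial^l$, with $l\in\mathbb Z$ and $\beta_1\leq1$, span $\cS[\partial^{-1}]$. Their symbols are linearly independent, and depend only on the null line $x+\C\xi$. Hence the symbols of $\cK$ lie in the field $\cF$ of rational functions on the variety of null lines. We say that a series in $\cK[[\e]]$ has order at most $l$ if all its coefficients do. It then has a symbol of order $l$ in $\cF[[\e]]$.

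Let $\ell$ be the generic null line, defined over $\cF$. Its reflection at the $j$-th branch is defined over $\cF[[\e]]$ and reduces to $s\ell$ modulo $\e$. Substituting it for $\ell$ defines an automorphism $\sigma_j$ of $\cF[[\e]]$ over $\C[[\e]]$.

\begin{lema}\label{lema:egorov}
Conjugation by $S_j$ preserves the series of order at most $l$, and acts on their symbols as $\sigma_j$.
\end{lema}

\begin{proof}
Write $A^*=S_jAS_j^{-1}$. The elements $X_i=\Theta^{-1}y_i\Theta$ and $Z_i=\Theta^{-1}\partial_i\Theta$ satisfy $X_i^*=X_i$ and $Z_i^*=Z_i$. From $[\partial_i,\varphi(y)]=\varphi_i(y)$ and $\partial^lR_i=y_i\partial^{l+1}-l\partial^{l-1}\partial_i$ we get
\[
\partial_i\Theta=\Theta\partial_i+\varphi_i(y)\Theta\partial,\qquad
\Theta R_i=y_i\Theta\partial-\varphi(y)\Theta\partial_i ,
\]
that is,
\begin{equation}\label{eq:XZ}
Z_i=\partial_i+\varphi_i(X)\partial,\qquad R_i=X_i\partial-\varphi(X)\partial_i .
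\end{equation}
Since $\varphi=O(\e)$, the second identity shows, by induction on the power of $\e$, that $X_i$ has order at most zero. It also shows that the symbol of $(\varphi(X),X)$ is the point where $\ell$ meets the branch. By the first identity, $Z_i$ has order at most one, and its symbol is a component of $\xi$ tangent to the branch.

Put $Y=\partial^*=-\partial+\sum_{k\geq1}\e^kY_k$. Conjugating \eqref{eq:XZ} and the relation $\Delta=0$,
\[
\partial_i^*=Z_i-\varphi_i(X)Y,\qquad R_i^*=X_iY-\varphi(X)\partial_i^*,\qquad Y^2+\sum_i(\partial_i^*)^2=0 .
\]
In the coefficient of $\e^k$ of the last identity, $Y_k$ appears only through $\partial Y_k+Y_k\partial$. By induction the other terms have order at most two, so $Y_k$ has order at most one. Thus $Y$, $\partial_i^*$ and $R_i^*$ have order at most one. Their symbols are the coordinates of a null line which meets the branch at the same point as $\ell$, has the same tangential direction, and reduces to $s\ell$. This is the reflection of $\ell$.

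So the lemma holds for $\partial^{\pm1}$, $\partial_i$ and $y_i$, and for the monomials above. It holds for their linear combinations, because their symbols cannot cancel. It passes to inverses, because the constant term $sAs$ of $A^*$ has the same order as $A$. Hence it holds on $\cK$, and on series.
\end{proof}

\subsection{The deformed group}
Let $G$ be the group generated by $S_1,\ldots,S_d$ in $(\cK\rtimes W)[[\e]]$.

\begin{prop}\label{prop:infinite}
The group $G$ is infinite.
\end{prop}

\begin{proof}
Suppose that it is finite. By Lemma~\ref{lema:egorov}, the $\sigma_j$ generate a finite group. The line $\ell$ meets $\psi^\e=0$ in exactly $d$ points, one on each branch, and its reflections are the lines $\sigma_j\ell$. If $\sigma$ belongs to the group, then $\sigma$ fixes the coefficients of $\psi^\e$, so the reflections of $\sigma\ell$ are the lines $\sigma\sigma_j\ell$. Hence the orbit of $\ell$ with respect to $\psi^\e$ is finite.

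Dilating by $1/\e$, we obtain a null line $\ell'$ over $\cF((\e))$ whose orbit with respect to $\psi$ is finite. This line lies in no proper subvariety defined over $\C$. The conclusion of Lemma~\ref{lema:orbits} remains valid over algebraically closed extensions of $\C$, so every irreducible factor of $\psi$ defines a hyperplane or a sphere. Spheres are excluded, because $\psi_d$ is a product of linear forms.

The orbit of $\ell'$ is then its orbit under the group generated by the reflections in these affine hyperplanes. No isometry other than the identity fixes a generic null line, so this group is finite. It therefore has a fixed point, which lies on all the hyperplanes. Thus $\psi=0$ is a cone. A ray from its vertex through a point of $\Omega'$ where $\psi\neq0$ leaves $\Omega'$ at a point where $\psi\neq0$. This contradicts $\psi=0$ on $\partial\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:star} when $\psi_d$ is exceptional]
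Reduction modulo $\e$ maps $G$ onto the finite group $W$. By Proposition~\ref{prop:infinite}, its kernel contains an element
\[
T=1+\e^{k_0}A+\cdots,\qquad A\in\cK,\quad A\neq0,
\]
which depends only on $\psi$. Taking determinants in $W$, we see that $T$ is a product of an even number of the $S_j$. By Lemma~\ref{lema:odd}, $(T-1)\mathbf u\equiv0\pmod{\e^L}$. Since $T-1$ is $\e^{k_0}$ times a unit of $\cK[[\e]]$, Lemma~\ref{lema:torsion} gives \eqref{eq:goal}.
\end{proof}

This completes the proof of Theorem~\ref{theo:main}.

\begin{rema}
Theorem~\ref{theo:star} involves no hypothesis on the growth of solutions. Such a hypothesis enters only through \eqref{eq:unif}, which makes the boundary algebraic and keeps $M/N$ bounded in Theorem~\ref{theo:method}. Our argument does not exclude a domain satisfying \eqref{A} on which $\deg u/\deg F$ is unbounded.
\end{rema}

\end{document}
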